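\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\def\pa{\partial}
\def\ra{\rightarrow}
\def\eps{\varepsilon}
\newenvironment{pf}{\noindent{\it Proof.--} }{\hfill$\square$\medskip}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{conj}{Conjecture}[section]

\begin{document}

\title{On classical and quantum completeness on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We work on a closed connected manifold $X$ with a smooth positive density
$|dx|$. Let $P$ be a differential operator of degree at most $2$ with smooth
coefficients, symmetric on $C^\infty(X)\subset L^2=L^2(X,|dx|)$. Its adjoint
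$P^\star$ has domain $\{u\in L^2\,|\,Pu\in L^2\}$. One calls $P$
{\it essentially self-adjoint} (ESA), or {\it quantum complete}, when $P^\star$
coincides with the closure $\bar P$.

In coordinates where $|dx|$ is the Lebesgue measure, write
$P=\sum\pa_k a_{kl}\pa_l+\sum b_k\pa_k+c$. The {\it symbol} of $P$ is the real
function $p=p_2+p_1$ on $T^\star X$, where $p_2=-\sum a_{kl}\xi_k\xi_l$ and
$p_1=i\sum b_k\xi_k$. One calls $P$ {\it classically complete} when all
Hamiltonian trajectories of $p$ are defined on $\R$. For the Laplacian $\Box_g$
of a Lorentzian metric $g$, this is geodesic completeness. Colin de Verdi\`ere
and Le Bihan \cite{CL} proposed the

\begin{conj}\label{conj}
$P$ is ESA if and only if it is classically complete.
\end{conj}

{\bf In which dimensions is this true?} The answer is given by the

\begin{theo}\label{main}
\begin{enumerate}
\item The conjecture holds for every operator on the circle.
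\item It holds on a closed surface whenever the quadratic form $p_2$ is
everywhere non degenerate, in particular for all Lorentzian Laplacians.
\item In each dimension $d\geq3$, both implications fail for Lorentzian
Laplacians: there is a geodesically complete closed Lorentzian manifold on which
$\Box_g$ is not ESA, and an incomplete one on which $\Box_g$ is ESA.
\item On the $2$-torus there is an operator, with degenerate $p_2$, which is
ESA and not classically complete.
\end{enumerate}
\end{theo}

Thus the conjecture is true exactly in dimension $1$, and its restriction to non
degenerate principal symbols is true exactly in dimensions $1$ and $2$.

Here is what was known. In \cite{CL}, the conjecture is proved in degree $1$, on
the circle when the zeroes of the leading coefficient have finite order, and for
two classes of Lorentzian tori: the conformally flat ones, and the generic class
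of those having a closed null leaf whose Poincar\'e map is not infinitely tangent
to the identity. Taira \cite{Tai} treats pseudo-differential operators of real
principal type on the circle, as well as the Clifton-Pohl torus. Falbel \cite{Fal}
considers graphs. Mehdi and Olbrich \cite{MO} recall the conjecture and confirm
it for certain locally symmetric spaces. Without compactness, the two notions were
known to differ: see \cite[Appendix to X.1]{RS} for potentials on a half-line, and
Kami\'nski \cite{Kam}, who turns one of these into a complete Lorentzian metric on
$\R^4$ whose Laplacian is not ESA. Our Lorentzian examples also come from
one-dimensional potentials. The difficulty is that compactness forces these
potentials to be self-similar.

The proof of part 2 also shows that a null complete closed Lorentzian surface is
geodesically complete. This is the two-dimensional case of a conjecture of Romero
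and S\'anchez (see \cite[sec.~1.2]{Meh}). Carri\`ere and Rozoy \cite{CR} obtained
it generically among tori having a null foliation by circles.

\section{General facts on ESA operators}\label{sec:facts}

We will use the following classical results.

\begin{enumerate}
\item[(F1)] $P$ is ESA if and only if $\ker(P^\star\pm i)=\{0\}$, and if and only
if $\Imm\langle Pu,u\rangle=0$ for all $u\in D(P^\star)$.
\item[(F2)] If $u_n\in D(\bar P)$, $u_n\ra u$ in $L^2$ and $Pu_n$ is bounded in
$L^2$, then $u\in D(\bar P)$. Indeed the graph of $\bar P$ is weakly closed.
\item[(F3)] (Friedrichs \cite{Fr}.) If $L$ has degree $1$ and $u,Lu\in L^2$, there
are smooth $u_n$ with $(u_n,Lu_n)\ra(u,Lu)$ in $L^2\times L^2$. In degree $2$, the
commutators of $P$ with Friedrichs mollifiers are uniformly bounded from $H^1$ to
$L^2$, so that $H^1\cap D(P^\star)\subset D(\bar P)$ by (F2).
\item[(F4)] (Weyl; see \cite[Appendix to X.1]{RS}.) Let $Q$ be real and continuous
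on $\R$, and bounded near $-\infty$. The operator $d_t^2+Q$ is {\it limit circle}
at $+\infty$ if all solutions of $u''+Qu=0$ are $L^2$ near $+\infty$, and
{\it limit point} otherwise. Adding a bounded function to $Q$ does not change the
type. The equations $u''+Qu=\pm iu$ have non zero solutions in $L^2(\R)$ exactly in
the limit circle case.
\end{enumerate}

If $P$ is elliptic, it is ESA by elliptic regularity and classically complete
because $p$ is proper. The letters $C,c$ in estimates stand for positive constants.

\section{Sturm-Liouville operators on the circle}

\subsection{Main result}

On $S^1=\R/\Z$ we have
\[ P=d_xa\,d_x-ib\,d_x-\tfrac i2b'+c,\qquad p=-a\xi^2+b\xi , \]
with $a,b,c$ smooth and real. Let $F$ be the boundary of the set $a^{-1}(0)$. It
may be infinite, and even of positive measure.

\begin{theo}\label{circle}
Classical completeness and quantum completeness of $P$ are both equivalent to
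\begin{equation}\label{cond} a'=b=0\ \hbox{ on }F. \end{equation}
\end{theo}

The end points of the components of $\{a\neq0\}$ are dense in $F$. So if
(\ref{cond}) fails, we may assume, after a translation and a reflection, that
$a(0)=0$, that $a\neq0$ on some $]0,\delta]$, and that we are in one of the cases
\[ \hbox{(A)}\quad b(0)\neq0,\qquad\qquad \hbox{(B)}\quad b(0)=0,\ a'(0)\neq0 . \]
If (\ref{cond}) holds and $F\ne\emptyset$, the distance $d$ to $F$ satisfies
$|a|\leq Cd^2$ and $|a'|+|b|\leq Cd$. If $F=\emptyset$, then $P$ is elliptic or of
degree at most $1$, and it is complete in both senses. We leave this case aside.

\subsection{Classical completeness}

Hamilton's equations are $\dot x=-2a\xi+b$, $\dot\xi=a'\xi^2-b'\xi$. The incomplete
trajectories are those of \cite{CL}. In case (A), we have $\dot x=-b$ on the
invariant curve $\xi=b/a$, $x>0$. Hence $x$ reaches $0$ at a finite, positive or
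negative, time, while $|\xi|\ra\infty$. In case (B), the fibre $x=0$ is invariant and
carries a Riccati equation with blow-up.

Assume (\ref{cond}). The fibres over $F$ are invariant, and the equation is linear
on them. On any other trajectory, of energy $E$, we have
$\dot x^2=b^2-4aE\leq Cd^2$. In bounded time, $x$ therefore stays in a compact part
of a component of $S^1\setminus F$. Either $a$ has no zero on this component and
$p=E$ bounds $\xi$, or $a\equiv0$ on it and the equation for $\xi$ is linear. The flow
is complete.

\subsection{Quantum completeness}

For $u\in L^2$, put $w=au'-ibu=(au)'-(a'+ib)u$. Then $Pu=w'+(\frac i2b'+c)u$, so
$u\in D(P^\star)$ means $w\in H^1$. In that case the current
$j=\Imm(w\bar u)+\frac12b|u|^2$ satisfies
\begin{equation}\label{current}
j'=\Imm(Pu\,\bar u)=\Imm(w'\bar u)+\tfrac12b'|u|^2\quad\hbox{on }S^1\setminus F .
\end{equation}
This is a direct computation for smooth $u$. It extends by elliptic regularity where
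$a\neq0$, and by (F3) where $a$ vanishes identically.

Assume (\ref{cond}), and let $u\in D(P^\star)$ and $z\in F$. Pair $w$ with
$\eps^{-1}\varphi((x-z)/\eps)$, where $\varphi\in C_c^\infty(]-1,1[)$ has integral
$1$. By the bounds on $a,a',b$, the result is $O(\int_{|x-z|\leq\eps}|u|)$, which tends
to $0$. Hence $w=0$ on $F$, so $|w|\leq Cd^{1/2}$ and
$|j|\leq C(d^{1/2}|u|+d|u|^2)$. By (\ref{current}), $j$ has a limit at each end of each
component of $S^1\setminus F$. A non zero limit would force $|u|^2\geq c/d$ near that
end, which is impossible. So $\Imm(Pu\,\bar u)$ has integral $0$ on each component. It
vanishes almost everywhere on $F$, because $w'$ and $b'$ do. By (F1), $P$ is ESA.

Assume that (\ref{cond}) fails. Let $\chi$ be a real cut-off function equal to $1$ near
$0$, with small support. In case (A), take $u={\bf1}_{x>0}\,\chi e^{iS}$ with $S'=b/a$.
The function $au$ is Lipschitz and $w={\bf1}_{x>0}\,a\chi'e^{iS}$ is smooth. We find
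$j(0^+)=b(0)/2$ and $j(0^-)=0$. In case (B), take $u=\chi\,(\log|x|+i{\bf1}_{x>0})$. Near
$0$, $w=a/x-ibu$ is in $H^1$, and $j(0^+)=-a'(0)$, $j(0^-)=0$. In both cases
$u\in D(P^\star)$ is smooth away from $0$, and
$\Imm\langle Pu,u\rangle=j(0^-)-j(0^+)\neq0$. Theorem \ref{circle} is proved.

\section{Lorentzian operators on surfaces}

\subsection{General facts and main result}

Let $X$ be a surface and let $p_2$ be the dual form of a Lorentzian metric $g$. The
lower order terms of $P$ are arbitrary. At each point, the frames $(V,W)$ with
$p_2=\xi(V)\xi(W)$ form a set with four components. So there is a connected Galois
cover $\tilde X\ra X$, of degree at most $4$, carrying such a frame globally. It is a
torus, and the orbits of $V$ and of $W$ are the leaves of its two {\it null
foliations}.

\begin{theo}\label{surf}
The following properties are equivalent:
\begin{enumerate}
\item[(i)] $P$ is ESA;
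\item[(ii)] $P$ is classically complete;
\item[(iii)] the null geodesics of $g$ are complete;
\item[(iv)] each null foliation of $\tilde X$ has either only closed leaves or no
closed leaf.
\end{enumerate}
\end{theo}

\begin{coro}
A null complete closed Lorentzian surface is geodesically complete. In particular,
geodesic completeness of such surfaces is conformally invariant.
\end{coro}

\begin{rem}
By Denjoy's theorem, (iv) says that each foliation is topologically linearizable. The
implication (iii)$\Rightarrow$(iv) is due to Carri\`ere and Rozoy \cite{CR}. They prove
the converse when both foliations are $C^1$-linearizable, or when one of them is a
foliation by circles. We need no condition on the rotation numbers.
\end{rem}

We lift $P$ to $\tilde X$. This does not affect classical completeness, and if the lift
is ESA then so is $P$, by (F1). Conjugating $P$ by a positive function, which does not
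change $p$, we may assume that the frame $(V,W)$ has area $1$ for $|dx|$. Write
\[ [V,W]=aW+bV . \]
Then $\dv V=-a$ and $\dv W=b$, so the real operator $W^\star V$ is symmetric (the stars
here denote formal adjoints). The difference $P-W^\star V$ is symmetric of degree $1$.
Hence there are real functions $\alpha,\beta$ and a smooth function $r$ such that
\begin{equation}\label{factor}
P=M^\star L+r=L^\star M+\bar r,\qquad L=V+i\alpha,\quad M=W+i\beta .
\end{equation}
The symbol is $p=vw-\alpha\beta$, with $v=\xi(V)+\alpha$ and $w=\xi(W)+\beta$. The
derivative of $w$ along the Hamiltonian field of $v$ is $aw+bv$ plus a smooth function on
$\tilde X$. Along a trajectory of energy $E$, we therefore have
\begin{equation}\label{ham}
\dot x=wV+vW,\qquad vw=O(1),\qquad \dot w=aw^2+O(1+|w|),
\end{equation}
with constants which are uniform for bounded $E$.

\subsection{Almost invariant weights}

Both kinds of completeness will come from the following lemma. The same statement holds
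for $W$, with $-b$ in place of $a$.

\begin{lemm}\label{weights}
Assume that the orbits of $V$ are all closed, or that none is closed. There are smooth
functions $h_n\geq1$ on $\tilde X$, with $\min h_n\ra\infty$, such that, uniformly in $n$,
\[ |Vh_n-ah_n|\leq C,\qquad |dh_n|\leq Ch_n^2 . \]
\end{lemm}

\begin{pf}
Replace $(V,W)$ by any frame $(\kappa V,\lambda W+\nu V)$. Then $a$ becomes
$\kappa(a+V\lambda/\lambda)$, and constant multiples of $|\lambda|h_n$ have the required
properties in the new frame if the $h_n$ have them in the old one. So we may choose the
frame freely in this class.

A foliation of the torus as in the statement is the suspension of a smooth orientation
preserving diffeomorphism $f$ of the circle. This $f$ has finite order in the first case,
and an irrational rotation number in the second (see \cite[sec.~14.2]{KH}). We may thus
assume that there is a fibration $\varpi:\tilde X\ra\R/\Z$ with $V\varpi=1$ and
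$W\varpi=0$. Then $[V,W]=aW$, and the flow $\phi_s$ of $V$ satisfies
\begin{equation}\label{jac}
d\phi_s(W)=J_s\,(W\circ\phi_s),\qquad J_s=\exp\Big(-\int_0^sa\circ\phi_{s'}\,ds'\Big).
\end{equation}
Differentiating, we obtain
\begin{equation}\label{djac}
VJ_s-aJ_s=\pa_sJ_s,\qquad W\log J_s=-\int_0^s\big((Wa)\circ\phi_{s'}\big)J_{s'}\,ds' .
\end{equation}
There are integers $0<q_1<q_2<\cdots$ with $|\log(f^{q_j})'|\leq C$ on the whole circle.
If $f$ has finite order, take the multiples of the order. Otherwise, take the denominators
of the convergents of the rotation number, and use Denjoy's inequality
$|\log(f^{q_j})'|\leq{\rm Var}(\log f')$ (see \cite[chap.~VI]{He}). Every point reaches the
section in time at most $1$, so $C^{-1}\leq J_{q_j}\leq C$ on $\tilde X$. Put
\[ h_n=\int_0^{q_n}J_s\,ds . \]
Each interval $[q_j-1,q_j]$ with $j\leq n$ contributes at least $c$, so $h_n\geq cn$. By
(\ref{djac}), $Vh_n-ah_n=J_{q_n}-1$ is bounded, and $|W\log J_s|\leq Ch_n$ for
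$0\leq s\leq q_n$. Hence $|Wh_n|\leq Ch_n^2$ and $|Vh_n|\leq Ch_n$. We conclude by
multiplying all the $h_n$ by one constant.
\end{pf}

\subsection{Classical completeness}

Assume (iv), and consider a trajectory defined on $[0,t_*[$ with $t_*<\infty$. By
(\ref{ham}), the function $F_n=w/h_n$ satisfies
\[ \dot F_n=-(Vh_n-ah_n)F_n^2-vw\,\frac{Wh_n}{h_n^2}+O(1+|F_n|). \]
So $\arctan F_n$ is Lipschitz in time, with a constant $C_1$ independent of $n$. Choose
$t_0<t_*$ with $C_1(t_*-t_0)<1$, and then $n$ so large that $|F_n(t_0)|<1/2$. We get
$|\arctan F_n|<3/2<\pi/2$ on $[t_0,t_*[$, so $w$ is bounded. The weights of the other
foliation bound $v$. The trajectory thus stays in a compact set and extends beyond $t_*$.
Negative times are handled in the same way. This proves (ii) and, taking $P=\Box_g$, also
(iii).

\subsection{Quantum completeness}

Assume (iv), and let $u\in D(P^\star)$ on $\tilde X$. We show that $u\in D(\bar P)$.

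\medskip
{\it First step: separating the two foliations.} Choose a pseudo-differential operator $B$
of order $0$, microlocally equal to $1$ near $\{\xi(V)=0\}$ and to $0$ near
$\{\xi(W)=0\}$. The commutator $[P,B]$ has order $1$. Its microsupport lies in the elliptic
set of $P$, where $u$ is microlocally $H^2$. So $PBu\in L^2$, that is
$M^\star LBu\in L^2$. As $M^\star$ is elliptic on the microsupport of $B$, we get
$LBu\in H^1$. Similarly $M(1-B)u\in H^1$. The two foliations play the same role, so we may
assume from now on that
\[ u\in L^2,\qquad Lu\in H^1 . \]

{\it Second step: smoothing at the scale $1/h_n$.} Put $\ell=\eps/h_n$ and $Y=\ell W$. By
Lemma \ref{weights}, $\|\ell\|_{C^1}\leq C\eps$ for all $n$, and $\ell\ra0$ uniformly as
$n\ra\infty$. Fix $\eps>0$ so small that, for all $n$, we have $|\dv Y|\leq1/2$ and
$|\ell b|+|W\ell|\leq1/2$, and that the flow $\psi_s$ of $Y$ satisfies
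$\|d\psi_s\|\leq e^{|s|/2}$.

If $k$ is smooth and real with $|k|\leq1/2$, the real part of the quadratic form of $1+k+Y$
is at least $\frac14\|\cdot\|^2$, and the same holds for its formal adjoint. By (F3),
\begin{equation}\label{inv}
1+k+Y:\{\varphi\in L^2\,|\,Y\varphi\in L^2\}\ra L^2\ \hbox{ is bijective, with inverse of norm }\leq4 .
\end{equation}
Define $u_n=(1+Y)^{-1}u$. Then $u_n\ra u$ in $L^2$: this is clear for smooth $u$, since
$u_n-u=-(1+Y)^{-1}Yu$, and it follows in general from (\ref{inv}). We have
\[ [L,Y]=(V\ell+a\ell)W+\ell bL-i\ell(W\alpha+b\alpha),\qquad \ell Wu_n=u-u_n . \]
Applying $L$ to $(1+Y)u_n=u$ therefore gives
\begin{equation}\label{comm}
(1+\ell b+Y)Lu_n=Lu+\ell G_n,
\end{equation}
where
\[ G_n=\eps^{-1}(Vh_n-ah_n)(u-u_n)+i(W\alpha+b\alpha)u_n . \]
By Lemma \ref{weights}, $\|G_n\|\leq C\|u\|$.

Let us check that $Lu_n\in L^2$. If $u$ is smooth, then
$u_n=\int_0^\infty e^{-s}\,u\circ\psi_{-s}\,ds$ is $C^1$, so (\ref{comm}) gives
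$Lu_n=(1+\ell b+Y)^{-1}(Lu+\ell G_n)$. For fixed $n$, the right-hand side depends
continuously on $(u,Lu)\in L^2\times L^2$. By (F3), the formula holds for our $u$ as well.
Since $Wu_n=(u-u_n)/\ell$ is also in $L^2$, we have $u_n\in H^1$.

\medskip
{\it Third step: a uniform bound.} Write $Lu_n=Lu+\ell z_n$, with $z_n\in L^2$. Dividing
(\ref{comm}) by $\ell$, we find
\[ (1+\ell b+W\ell+Y)z_n=G_n-(W+b)Lu . \]
The right-hand side is bounded in $L^2$ because $Lu\in H^1$. By (\ref{inv}), $z_n$ and
$Yz_n$ are bounded in $L^2$. So are $Lu_n$ and $WLu_n=WLu+(W\ell)z_n+Yz_n$, and hence so is
$Pu_n$, by (\ref{factor}). Now (F3) gives $u_n\in D(\bar P)$, and (F2) gives
$u\in D(\bar P)$. This proves (i).

\subsection{Spiralling leaves}

Assume that (iv) fails. Say that $V$ has a closed orbit and a non closed orbit ${\cal O}$.
The closed orbit is not contractible, since $V$ has no zero. Cutting along it and applying
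the Poincar\'e-Bendixson theorem in the resulting annulus, we see that ${\cal O}$ spirals in
positive time onto a closed orbit $\gamma$.

\medskip
{\it A strip of finite area.} Near $\gamma$, short orbits of $W$ are the fibres of a map
$\varpi$ onto $\R/\Z$. Replacing $(V,W)$ by $(\kappa V,W/\kappa)$ with $\kappa>0$, we may
assume that $V\varpi=1$ there. Then (\ref{jac}) and (\ref{djac}) hold near $\gamma$.

Choose $o\in{\cal O}$ close to $\gamma$, and let $z\mapsto I(z)$, $|z|<\delta_0$, be the
orbit of $W$ with $I(0)=o$. The Poincar\'e map is increasing and its iterates move $o$
strictly towards $\gamma$. For small $\delta_0$, the iterates of the arc $I$ are therefore
disjoint and converge to $\gamma$. Thus $(s,z)\mapsto\phi_s(I(z))$, $s>0$, gives coordinates
on an open strip $\Sigma$ close to $\gamma$. With $J(s,z)=J_s(I(z))$, we have
\[ V=\pa_s,\qquad W=J^{-1}\pa_z,\qquad |dx|=J\,ds\,dz,\qquad \pa_sJ=-aJ . \]
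We now use the classical distortion argument of Denjoy and Schwartz. By (\ref{djac}),
$|\pa_z\log J(s,z)|\leq C\int_0^\infty J(s',z)\,ds'$. The integral of the right-hand side in
$z$ is finite, because $\Sigma$ has finite area. So, with $m(s)=J(s,0)$,
\begin{equation}\label{dist}
C^{-1}m\leq J\leq Cm,\qquad \int_0^\infty m<\infty,\qquad |\pa_z\log J|\leq C,\qquad J\leq C .
\end{equation}
The last bound comes from $|m'|\leq Cm$.

\medskip
{\it Failure of (ii) and (iii).} Consider the trajectory starting at $(s,z)=(1,0)$ with $v=0$
and $Jw=N\geq1$. Its energy does not depend on $N$. Put $F=Jw$. By (\ref{ham}) and
(\ref{dist}), as long as the trajectory lies over $\Sigma$,
\[ \dot F=vw\,\pa_z\log J+O(J+|F|)=O(1+|F|),\qquad J\dot s=F,\qquad F\dot z=vw=O(1). \]
So there is $t_0>0$, independent of $N$, such that $F\geq N/2$, $\dot s>0$ and
$|\dot z|\leq C/N$ up to time $t_0$, as long as the trajectory exists and lies over $\Sigma$.
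For large $N$ it cannot leave $\Sigma$ during this time. If it existed up to $t_0$, we would
have $Nt_0/2\leq\int J\dot s\,dt\leq C\int_0^\infty m$, which is false for large $N$. The flow
is not complete. When $p=p_2$, the trajectory is a null geodesic.

\medskip
{\it Failure of (i).} We need a function on $X$, so we first take care of the deck
transformations $\theta\neq{\rm Id}$. Such a $\theta$ maps null leaves to null leaves. It has
finite order and no fixed point, so it cannot preserve ${\cal O}\simeq\R$. Two distinct null
leaves meet in an at most countable set. We can therefore choose $o$ so that
$\theta(o)\notin{\cal O}\cup\gamma$ for every $\theta\neq{\rm Id}$.

Let $0<\delta<\delta_0$. Take a real $\varphi\in C_c^\infty(]-\delta,\delta[)$, $\varphi\ne0$,
and a real smooth $\chi$ equal to $0$ for $s\leq\delta/2$ and to $1$ for $s\geq\delta$. With
$S(s,z)=\int_0^s\alpha(s',z)\,ds'$, define
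\[ u=\chi(s)\varphi(z)e^{iNz-iS}\ \hbox{ on }\Sigma,\qquad u=0\ \hbox{ elsewhere}. \]
The smooth functions $(1-\chi(s-k))u$ converge to $u$ in $L^2$ as $k\ra\infty$. Since $\Sigma$
has finite area, their images under $L$ converge too, and we get, on the whole of $\tilde X$,
\[ Lu=\chi'(s)\varphi(z)e^{iNz-iS}\in C_c^\infty(\Sigma). \]
So $Pu\in L^2$. The sum $\tilde u=\sum_\theta u\circ\theta$ over the deck group comes from an
element of $D(P^\star)$ on $X$.

By (\ref{dist}), the support of $u$ lies within distance $C\delta$ of the closure of the
positive orbit of $o$, which is contained in ${\cal O}\cup\gamma$. The support of $Lu$ lies
within distance $C\delta$ of $o$. For small $\delta$, we thus have $\tilde u=u$ near the support
of $Lu$. Fix such a $\delta$. As $N\ra\infty$,
\[ \langle Pu,\tilde u\rangle=\langle Lu,Mu\rangle+O(1)
=-iN\int\chi'\chi\,ds\int\varphi^2dz+O(1)=-\frac{iN}2\int\varphi^2dz+O(1). \]
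Since $\langle P\tilde u,\tilde u\rangle$ is this number times the degree of the cover, it is
not real for large $N$. By (F1), $P$ is not ESA on $X$. This completes the proof of Theorem
\ref{surf}, and of part 2 of Theorem \ref{main}.

\section{Counterexamples}

\subsection{A family of Lorentzian metrics}

The matrix ${\cal A}=\left(\begin{smallmatrix}5&12\\2&5\end{smallmatrix}\right)$ acts on the
torus ${\mathbb T}^2$, with eigenvalues $\Lambda=5+2\sqrt6$ and $\Lambda^{-1}$. Take linear
coordinates with ${\cal A}(x_1,x_2)=(\Lambda x_1,\Lambda^{-1}x_2)$. The characters of
${\mathbb T}^2$ are the $e^{i\xi\cdot x}$, with $\xi$ in a lattice $\Xi$. The eigendirections are
irrational, so $\xi_1\neq0$ for every $\xi\in\Xi\setminus0$. We scale $x_1$ so that $\xi_1=1$ for
some $\xi\in\Xi$.

A {\it profile} is a smooth function $\rho$ on an interval $[0,T]$, positive in the interior and
flat at both ends. It defines a smooth function $U$ on $\R$ by
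\[ U(t+nT)=\Lambda^{2n}\rho(t),\qquad 0\leq t\leq T,\quad n\in\Z . \]
Let $X$ be the quotient of $\R\times{\mathbb T}^2$ by $(t,x)\mapsto(t+T,{\cal A}x)$. This closed
$3$-manifold carries the Lorentzian metric
\[ g=dt^2+2\,dx_1dx_2+U(t)\,dx_2^2,\qquad\hbox{with}\quad
\Box_g=\pa_t^2+2\pa_1\pa_2-U(t)\,\pa_1^2 . \]

\begin{prop}\label{model}
1) The metric $g$ is geodesically complete if and only if $\int_0^T\log\rho=-\infty$.

2) $\Box_g$ is ESA if and only if $d_t^2+\xi_1^2U$ is limit point at $+\infty$ for every
$\xi\in\Xi\setminus0$.
\end{prop}

\begin{pf}
1) We work on the universal cover, with the Hamiltonian $\tau^2+2\xi_1\xi_2-U\xi_1^2$. The
momenta $\xi_1,\xi_2$ are constant, so $\dot t^2=4\tau^2\leq C(1+U)$. A trajectory can be
continued as long as $t$ is bounded, and $U$ is bounded near $-\infty$. Hence $g$ is complete if
$\int_0^\infty(1+U)^{-1/2}=\infty$. If this integral is finite, the null geodesic with
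$\xi=(1,-1/2)$ and $\tau=\sqrt{1+U}$ reaches $t=+\infty$ in finite time. Finally, the integral
equals $\int_0^T\sum_{n\geq0}(1+\Lambda^{2n}\rho)^{-1/2}$, and the sum is comparable to
$1+\log^+(1/\rho)$.

2) Expand a function on $X$ as $\sum u_\xi(t)e^{i\xi\cdot x}$. Then
$u_\xi(t+T)=u_{{\cal A}\xi}(t)$, where ${\cal A}\xi=(\Lambda\xi_1,\Lambda^{-1}\xi_2)$. The orbits
of ${\cal A}$ in $\Xi\setminus0$ are infinite. So $L^2(X)$ is the orthogonal sum of $L^2(\R/T\Z)$
and of one copy of $L^2(\R)$ for each of these orbits. On these summands, $\Box_g$ acts on
distributions as $d_t^2$ and as $d_t^2+\xi_1^2U-2\xi_1\xi_2$. The result follows from (F1) and
(F4).
\end{pf}

Taking the product with a flat Riemannian torus affects neither geodesic completeness nor, by
Fourier series, the ESA property. It is therefore enough to prove part 3 of Theorem \ref{main} for
$d=3$.

\subsection{Quantum completeness without classical completeness}

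We use parametric resonance near a flat zero of $\rho$. This mechanism, and the coefficient $q$
below, are borrowed from the ill-posedness examples of Colombini, De Giorgi and Spagnolo
\cite{CDS,CS}.

\begin{prop}\label{LP}
There is a profile with $\log\rho\in L^1$ such that $d_t^2+\mu^2U$ is limit point at $+\infty$ for
every real $\mu\neq0$.
\end{prop}

\begin{pf}
Let $q(x)=1+\frac12\sin2x-\frac1{16}\cos^4x>0$. The equation $y''+qy=0$ has the solution
$\cos x\,\exp(\frac14\int_0^x\cos^2)$, so its monodromy over $2\pi$ is hyperbolic. The monodromy
${\cal M}$ of $y''+\lambda qy=0$ is then uniformly hyperbolic for $\lambda$ in some interval
$[1,\kappa]$ with $\kappa>1$. Since ${\cal M}^j+{\cal M}^{-j}=({\rm tr}\,{\cal M}^j)\,{\rm Id}$, all
real solutions satisfy, for these $\lambda$ and for $R\geq2\pi$,
\begin{equation}\label{growth}
\int_{-R}^Ry^2\geq c\,e^{cR}\big(y(0)^2+y'(0)^2\big).
\end{equation}

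Take $T=1$, $t_j=j^{-2}$ and $\chi_j(t)=\chi(j^3(t-t_j))$ for $j\geq2$. Here $0\leq\chi\leq1$ is
smooth, supported in $[-\frac14,\frac14]$ and equal to $1$ on $[-\frac18,\frac18]$. The $\chi_j$ have
disjoint supports. Put
\[ \rho(t)=\Big(1-\sum_j\chi_j(t)\Big)e^{-1/\sqrt{t(1-t)}}
+\sum_j\chi_j(t)\,\kappa^{-j}j^8\,q\big(j^4(t-t_j)\big). \]
On the support of $\chi_j$, each derivative of $\rho$ is $O(e^{-cj})$, and $\rho\geq e^{-Cj}$. So
$\rho$ is a profile, and $\int|\log\rho|\leq C+C\sum j\cdot j^{-3}<\infty$.

For large $k$, choose $j$ with $\lambda=k^2\kappa^{-j}\in[1,\kappa]$. If $u''+k^2\rho u=0$, then
$y(x)=u(t_j+j^{-4}x)$ solves $y''+\lambda qy=0$ for $|x|\leq j/8$. Let $u_1,u_2$ be real solutions
with Wronskian $1$. The corresponding functions $y$ have Wronskian $j^{-4}$, so (\ref{growth}) gives
\[ \int_0^1(u_1^2+u_2^2)\geq c\,j^{-8}e^{cj/8}. \]
This tends to infinity with $k$. On the $n$-th period of $u''+\mu^2Uu=0$, we apply it with
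$k=|\mu|\Lambda^n$. The solutions cannot all be $L^2$.
\end{pf}

By Proposition \ref{model}, this profile gives an incomplete metric whose Laplacian is ESA.

\medskip
\noindent{\it Proof of part 4 of Theorem \ref{main}.--} Keep the same $U$. Let $X$ be the torus
obtained as the quotient of $\R\times(\R\cup\infty)$ by $(t,z)\mapsto(t+1,\Lambda z)$. The field
$\pa_z$ is smooth on the projective line. Let $\pa_t$ and $\pa_z$ act on half-densities as Lie
derivatives. Then
\[ P=\pa_t^2-U(t)\,\pa_z^2 \]
descends to a smooth symmetric operator on $X$, which acts on functions once a density is chosen. Its
symbol is $-\tau^2+U\zeta^2$. The trajectory with $\zeta=1$ and $\tau=-\sqrt{1+U}$ reaches $t=+\infty$
in finite time.

Let $u(t,z)|dt\,dz|^{1/2}$ be in $\ker(P^\star\pm i)$, and let $\hat u$ be the Fourier transform of $u$
in $z$. Invariance reads $\hat u(t+1,\zeta)=\Lambda^{1/2}\hat u(t,\Lambda\zeta)$. Hence
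$\int_{1\leq|\zeta|<\Lambda}\int_\R|\hat u|^2dt\,d\zeta=2\pi\|u\|^2_{L^2(X)}$. For almost all such
$\zeta$, the function $\hat u(\cdot,\zeta)$ is an $L^2(\R)$ solution of $(d_t^2+\zeta^2U\pm i)\hat u=0$.
It vanishes by Proposition \ref{LP} and (F4). So $u=0$, and $P$ is ESA. \hfill$\square$

\begin{rem}
In dimension $4$ there is even a locally homogeneous example. Take ${\cal A}\in SL_3(\Z)$ with the
irreducible characteristic polynomial $x^3-5x^2+6x-1$, whose roots satisfy
$\lambda_1>\lambda_2>1>\lambda_3>0$. In eigen-coordinates, equip its mapping torus with
\[ g=dt^2+\lambda_1^{-2t}dx_1^2-\lambda_2^{-2t}dx_2^2+\lambda_3^{-2t}dx_3^2 . \]
As in Proposition \ref{model}, $-\Box_g$ splits into the operators
$-d_t^2+\lambda_1^{2t}\xi_1^2-\lambda_2^{2t}\xi_2^2+\lambda_3^{2t}\xi_3^2$. Every non zero lattice vector
has $\xi_1\neq0$, so each potential is bounded below, and $\Box_g$ is ESA by \cite[Theorem X.28]{RS}. But
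the null geodesic with $\xi=(0,1,0)$ and $\dot t=2\lambda_2^t$ is incomplete.
\end{rem}

\subsection{Classical completeness without quantum completeness}

For the geodesics to be slow, $\rho$ must be very flat at its zeroes. Each zero then reflects waves
strongly, and these reflections have to compensate one another at every period. We arrange this by
combining Legendre's equation with the arithmetic of $\Lambda$.

Let $f$ be a smooth, positive, even function on $\R$ with $f(\sigma)=\sigma+\sigma^{-1/2}$ for
$\sigma\geq1$. Define
\begin{equation}\label{profile}
t(\sigma)=\int_{-\infty}^\sigma f^{-2},\qquad T=t(+\infty),\qquad
\rho(t(\sigma))=\frac{f(\sigma)^4}{16\cosh^2\sigma}.
\end{equation}
Since $d_t=f^2d_\sigma$, all $t$-derivatives of $\rho$ tend to $0$ at both ends, so $\rho$ is a profile.
Moreover $\int_0^T\log\rho=-\infty$, because $\int|\sigma|f^{-2}d\sigma=\infty$. By Proposition
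\ref{model}, the metric $g$ is complete, and the next result finishes the proof of Theorem \ref{main}.

\begin{prop}
For the profile (\ref{profile}), $d_t^2+U$ is limit circle at $+\infty$.
\end{prop}

\begin{pf}
{\it First step: reduction to a perturbed Legendre equation.} The numbers
$m_n=(\Lambda^n+\Lambda^{-n})/2$ satisfy $m_0=1$, $m_1=5$ and $m_{n+1}=10m_n-m_{n-1}$. So they are
integers congruent to $1$ modulo $4$, and $\ell_n=(m_n-1)/2$ is an even integer. We have
\[ 16\,\ell_n(\ell_n+1)=\Lambda^{2n}-2+\Lambda^{-2n}. \]
By (F4), we may replace $\Lambda^{2n}\rho$ by $16\,\ell_n(\ell_n+1)\rho$ on the $n$-th period, for all
$n\geq1$. We identify this period with $[0,T]$ and write $\ell=\ell_n$. The function $w=fu$ of $\sigma$
then satisfies
\begin{equation}\label{leg}
w''+\frac{\ell(\ell+1)}{\cosh^2\sigma}\,w=sw,\qquad s=\frac{f''}f ,
\end{equation}
and $d_tu=fw'-f'w$, $u^2dt=w^2f^{-4}d\sigma$. The function $s$ is even, and
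$s=\frac34\sigma^{-7/2}(1+O(\sigma^{-3/2}))$ at $+\infty$.

\medskip
{\it Second step: the transfer matrix of one period.} Let $y_1=P_\ell(\tanh\sigma)$ and
$y_2=Q_\ell(\tanh\sigma)$ be the Legendre functions. They solve (\ref{leg}) with $s=0$, and have Wronskian
$1$. As $\ell$ is even, $y_1$ is even and $y_2$ is odd. Put
\[ H=\sum_{j=1}^\ell\frac1j=n\log\Lambda+O(1). \]
Lemma \ref{legendre} in the Appendix gives the following estimates, the integrals being over
$[0,\infty[$:
\[ \int sy_1^2=\tfrac3{10}H^{-5/2}+O(H^{-7/2}),\qquad \int|s|y_1^2=O(H^{-5/2}), \]
\[ \int|sy_1y_2|=O(H^{-3/2}),\qquad \int|s|y_2^2=O(H^{-1/2}). \]
Write $(w,w')=\lambda\,(y_1,y_1')+\nu\,(y_2,y_2')$. Then (\ref{leg}) becomes
\[ \frac d{d\sigma}\begin{pmatrix}\lambda\\H\nu\end{pmatrix}
=s\begin{pmatrix}-y_1y_2&-y_2^2/H\\Hy_1^2&y_1y_2\end{pmatrix}
\begin{pmatrix}\lambda\\H\nu\end{pmatrix}. \]
The coefficient matrix has norm $O(H^{-3/2})$ in $L^1([0,\infty[)$. So the fundamental matrix is uniformly
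bounded, and its limit at $+\infty$ is the identity plus the integral of the coefficient matrix, up to
$O(H^{-3})$. By Lemma \ref{legendre}, and since $f'\ra1$ and $f-\sigma f'\ra0$, the Cauchy data of $u$ at
$t=T$ are
\[ (u,d_tu)=\big(\nu(\infty),\,H\nu(\infty)-\lambda(\infty)\big). \]

Let $u_e$ and $u_o$ be the solutions for which $(\lambda,\nu)$ equals $(1,0)$ and $(0,1)$ at $\sigma=0$.
They are even and odd about $t=T/2$, and have Wronskian $1$. Call their Cauchy data at $t=T$ respectively
$(A_e,-B_e)$ and $(A_o,B_o)$. Then $A_eB_o+A_oB_e=1$, and the above gives
\[ A_e=\tfrac3{10}H^{-5/2}\big(1+O(H^{-1})\big),\qquad
B_e,\ A_o,\ B_o/H=1+O(H^{-3/2}). \]
By parity, their data at $t=0$ are $(A_e,B_e)$ and $(-A_o,B_o)$. Now let $u$ be any real solution on the
half-line, with Cauchy data $(\alpha_n,\beta_n)$ at $t=nT$. On the $n$-th period, $u=c_eu_e+c_ou_o$ with
\begin{equation}\label{coef}
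c_e=B_o\alpha_n+A_o\beta_n,\qquad c_o=-B_e\alpha_n+A_e\beta_n .
\end{equation}
Evaluating at the other end, we get
\begin{equation}\label{transfer}
\begin{pmatrix}\alpha_{n+1}\\\beta_{n+1}\end{pmatrix}
=-\begin{pmatrix}1-2A_eB_o&-2A_eA_o\\2B_eB_o&1-2A_eB_o\end{pmatrix}
\begin{pmatrix}\alpha_n\\\beta_n\end{pmatrix}.
\end{equation}

{\it Third step: an adiabatic invariant.} We have $A_eB_o=O(n^{-3/2})$. For suitable constants
$\omega,\kappa>0$, the sequences $\omega_n=\omega n^{-3/4}$ and $\kappa_n=\kappa n^{7/4}$ satisfy
\[ 2A_eA_o=\frac{\omega_n}{\kappa_n}\big(1+O(n^{-1})\big),\qquad
2B_eB_o=\omega_n\kappa_n\big(1+O(n^{-1})\big). \]
Put $z_n=(-1)^n(\kappa_n^{1/2}\alpha_n+i\kappa_n^{-1/2}\beta_n)$. Since
$(\kappa_{n+1}/\kappa_n)^{1/2}=1+\frac7{8n}+O(n^{-2})$, equation (\ref{transfer}) reads
\[ z_{n+1}=(1+i\omega_n)z_n+\frac7{8n}\,\bar z_n+O(n^{-3/2}|z_n|). \]
To remove the middle term, set $\zeta_n=z_n+i\gamma_n\bar z_n$ with $\gamma_n=-7/(16n\omega_n)$. Then
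$\gamma_n=O(n^{-1/4})$, $\gamma_{n+1}-\gamma_n=O(n^{-5/4})$ and $\frac7{8n}+2\gamma_n\omega_n=0$. Hence
$|\zeta_n|$ is comparable to $|z_n|$ for large $n$, and
\[ \zeta_{n+1}=(1+i\omega_n)\zeta_n+O(n^{-5/4}|\zeta_n|). \]
As $|1+i\omega_n|=1+O(n^{-3/2})$, the sequence $\zeta_n$ is bounded. So $\alpha_n=O(n^{-7/8})$ and
$\beta_n=O(n^{7/8})$.

\medskip
{\it Fourth step: the $L^2$ norm.} By (\ref{coef}), $|c_e|+H|c_o|=O(n^{7/8})$. The bound on the fundamental
matrix and parity give $|w|\leq Cn^{7/8}(|y_1|+|y_2|/H)$ for all real $\sigma$. By Lemma \ref{legendre},
$\int_\R(y_1^2+y_2^2/H^2)f^{-4}d\sigma=O(H^{-3})$. Therefore
\[ \int_{nT}^{(n+1)T}u^2\,dt=O(n^{7/4-3})=O(n^{-5/4}). \]
This is summable, so every solution is $L^2$ near $+\infty$.
\end{pf}

\section{Further questions}

Theorem \ref{main} leaves the following problems open.
\begin{enumerate}
\item On a closed surface, does classical completeness imply ESA when $p_2$ is allowed to degenerate?
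\item Our complete example uses flat functions. Is the Laplacian of a complete real analytic closed
Lorentzian manifold always ESA?
\item Is it ESA at least for the complete locally homogeneous ones?
\end{enumerate}

\appendix
\section{Appendix: Uniform bounds for Legendre functions}

The following estimates are classical. We include a proof, by Sonin's method, in the variable used above.

\begin{lemm}\label{legendre}
Let $\ell\geq1$ be an integer, $H=\sum_{j=1}^\ell1/j$, $y_1=P_\ell(\tanh\sigma)$ and
$y_2=Q_\ell(\tanh\sigma)$. With a constant $C$ independent of $\ell$,
\[ |y_1-1|+|y_1'|+|y_2-(\sigma-H)|+|y_2'-1|\leq Ce^{-(\sigma-H)}\quad\hbox{for }\sigma\geq H, \]
\[ |y_1|+|y_2|\leq Ce^{-(H-\sigma)/2}\quad\hbox{for }0\leq\sigma\leq H . \]
\end{lemm}

\begin{pf}
Recall that $P_\ell(1)=1$ and
\[ Q_\ell(x)=P_\ell(x)\,{\rm artanh}\,x-\sum_{j=1}^\ell\frac1jP_{j-1}(x)P_{\ell-j}(x). \]
So $y_1$ and $y_2$ are asymptotic at $+\infty$ to the affine functions $1$ and $\sigma-H$. If $y$ is one
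of them and $y_\infty$ its asymptote, then
\[ y(\sigma)=y_\infty(\sigma)-\int_\sigma^\infty(\sigma'-\sigma)\,
\frac{\ell(\ell+1)}{\cosh^2\sigma'}\,y(\sigma')\,d\sigma' . \]
As $e^H$ is comparable to $\ell$, we have $\ell(\ell+1)/\cosh^2\sigma\leq Ce^{-2(\sigma-H)}$. Gronwall's lemma,
applied to $y/(1+\sigma-H)$ on $[H,\infty[$, gives $|y|\leq C(1+\sigma-H)$. Inserting this in the integral
equation and in its derivative gives the first estimate.

For the second one, put $\cos\vartheta=\tanh\sigma$, so that $\sin\vartheta=1/\cosh\sigma$. The function
$Y=y\sqrt{\sin\vartheta}$ of $\vartheta$ solves $Y''+\Omega Y=0$, with
$\Omega=(\ell+\frac12)^2+1/(4\sin^2\vartheta)$. Since $\Omega$ decreases on $]0,\pi/2]$, so does
$Y'^2+\Omega Y^2$. At $\sigma=H$, $\sin\vartheta$ is comparable to $1/\ell$, and this quantity is $O(\ell)$ by the
first estimate. Hence $Y^2\leq C/\ell$ for $0\leq\sigma\leq H$, that is
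$y^2\leq C\cosh\sigma/\ell\leq Ce^{\sigma-H}$.
\end{pf}

\end{document}
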